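\documentclass[11pt, a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{a4wide}
\usepackage[colorlinks=true, linkcolor=black, citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\pa}{{\partial}}
\newcommand{\na}{{\nabla}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Id}{{\rm Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\msp}{\medskip \noindent}

\title{Every smooth dissipative deformation is an effective dynamics \\ for a dilute suspension of rigid spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
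We consider $n \gg 1$ identical rigid spheres of vanishing total volume, moving freely in a Stokes fluid under gravity and a body force. For well-separated spheres, the limit is the transport-Stokes system. We determine the possible smooth limits when no separation is assumed. A smooth incompressible motion of the cloud, not rigid at any time, is a limit if and only if it solves the Stokes equation with an extra symmetric stress, supported in the cloud, whose total dissipation is nonnegative. No other constitutive restriction survives. The result holds on any finite time interval, for any radii $(\log n)/n \ll r_n \ll n^{-1/3}$, and for the exact dynamics of spheres that never touch. The proof assembles the spheres into a linkage held together by lubrication forces.
\end{abstract}

\section{Introduction}
Let $B_i(t)$, $1 \le i \le n$, be disjoint closed balls of $\R^3$, with centers $x_i(t)$ and common radius $r_n$. They are immersed in a Stokes fluid, subject to a body force $g$, and they share a total weight $F \in \R^3$, possibly zero. Without inertia, their motion is governed by
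\begin{equation} \label{micro}
\begin{aligned}
& -\Delta u_n + \na p_n = g, \quad \dv u_n = 0 \quad \text{in } \R^3 \setminus \cup_i B_i, \qquad D(u_n) = 0 \quad \text{in } \cup_i B_i, \\
& \int_{\pa B_i} (2D(u_n) - p_n)\nu = -\int_{B_i} g - \frac{F}{n}, \\
& \int_{\pa B_i} (x-x_i) \times (2D(u_n) - p_n)\nu = -\int_{B_i} (x-x_i) \times g, \qquad \dot x_i = u_n(t,x_i),
\end{aligned}
\end{equation}
with decay at infinity. Here $D$ is the symmetric gradient and $\nu$ points out of the balls. We are interested in the dilute limit, in which $n r_n^3 \to 0$ and
\begin{equation} \label{H0} \tag{H0}
\frac1n \sum_{i=1}^n \delta_{x_i(0)} \to \rho_0(x) dx, \quad n \to +\infty .
\end{equation}
One looks for an effective model of the form
\begin{equation} \label{macro}
\pa_t \rho + \dv(\rho u) = 0, \qquad -\dv \big( 2D(u) + \Sigma \big) + \na p = g + \rho F, \qquad \dv u = 0,
\end{equation}
where $\Sigma$ is the stress due to the spheres. If they contribute independently, Einstein's computation gives $\Sigma \approx \frac{20\pi}{3} n r_n^3 \rho D(u)$, which vanishes in the limit. What remains is the {\em transport-Stokes system}, that is \eqref{macro} with $\Sigma = 0$.

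\msp
To neglect interactions, one needs the spheres to be separated in some sense. How much separation is needed is the guiding question of G\'erard-Varet's article \cite{GV}, which is our starting point. The available results are of three kinds.
\begin{itemize}
\item For frozen positions, Einstein's formula and its scalar analogue hold under mild conditions that exclude clustering \cite{GV,GVH,DG}.
\item For moving spheres, following \cite{JO}, the transport-Stokes system was derived by H\"ofer \cite{Hof} and Mecherbet \cite{Mec}, and Einstein's correction by H\"ofer and Schubert \cite{HS}. These works assume a quantitative separation of the initial data. It is also known that finer quantities, such as corrections to the orientation of the particles, need not have a mean-field description \cite{HMS}.
\item Without any separation, Feireisl, Roy and Zarnescu \cite{FRZ}, and then Bravin and the same authors \cite{BFRZ}, proved that sufficiently few balls have no effect on a Navier--Stokes flow. For balls of bounded mass density, the condition in \cite{BFRZ} is $n \ll r_n^{-3/5}$ up to a logarithm.
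\end{itemize}
This leaves open a basic question: {\em what are all the possible limits of \eqref{micro}?}

\msp
Static questions of this type have been studied in the theory of composites. Stiff fibers of vanishing volume can create nonlocal effects \cite{BB}, and Camar-Eddine and Seppecher \cite{CS} proved that every lower semicontinuous nonnegative quadratic form vanishing on rigid motions is a limit of elastic energies. The effective tensors of mixtures with a rigid phase were partly described in \cite{MHB}, and completely, for an isotropic matrix, in the preprint \cite{Bog}. In these results the geometry is fixed. In \eqref{micro}, we may choose it only at $t=0$. It then undergoes a deformation of order one, and nothing but the fluid holds the spheres together.

\msp
The goal of this paper is to answer the question for smooth motions that deform the cloud. Two conditions are easily seen to be necessary: $\Sigma$ is a symmetric tensor supported in the cloud, and $\int \Sigma : D(u) \ge 0$. We prove that they are sufficient. Thus, from one and the same initial density, identical spheres of vanishing volume can follow a smooth flow of a fluid with any increased viscosity, of a shear-thickening fluid, or of a fluid with a nonlocal dissipative law. They can also follow flows in which $\Sigma : D(u)$ is negative in most of the cloud.

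\section{Strategy and hypotheses for the convergence}
Let $H$ be the space of divergence-free fields in $\dot H^1(\R^3)^3 \cap L^6(\R^3)^3$, with scalar product
$$ (u,w) = \int_{\R^3} \na u : \na w = 2 \int_{\R^3} D(u) : D(w) $$
and norm $\|\cdot\|$. Let $\mR$ be the six-dimensional space of rigid velocity fields. For a configuration of centers $X = (x_1,\dots,x_n)$, we write $|X| = \max_i |x_i|$, we denote by $\rho_X$ the empirical measure, and by $V_X$ the space of $w \in H$ that are rigid in each ball. The field $u_n(t)$ is the element of $V_{X}$, $X = (x_i(t))_i$, such that
\begin{equation} \label{weak}
(u_n,w) = \int g \cdot w + F \cdot \int w \, d\rho_{X}, \qquad \forall w \in V_{X}.
\end{equation}
As long as the balls do not touch, their velocities are smooth functions of $(t,X)$, and the Cauchy--Lipschitz theorem applies.

\msp
We fix $T > 0$, a force $g \in C^\infty_c(\R \times \R^3)^3$, a smooth bounded connected open set $\mO$ (the initial cloud), and a bounded probability density $\rho_0$ vanishing outside $\mO$. The radii are any sequence such that
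\begin{equation} \label{H1} \tag{H1}
n r_n^3 \to 0, \qquad \frac{n r_n}{\log n} \to +\infty .
\end{equation}
Let $U \in C^\infty_c(\R \times \R^3)^3$ be divergence-free, with flow $\Phi_t$, and set $\mO_t = \Phi_t(\mO)$, $\rho_t = \rho_0 \circ \Phi_t^{-1}$. Our candidate limits are the maps $u : [0,T] \to H$ such that, for some such $U$,
\begin{equation} \label{H2} \tag{H2}
u(t) = U(t) \ \text{ in } \mO_t \quad \text{and} \quad D(u(t)) \not\equiv 0 \ \text{ in } \mO_t, \qquad \forall t \in [0,T].
\end{equation}
The gradient of $u$ is allowed to jump across $\pa \mO_t$. We say that $u$ is {\em attainable} if, for all large $n$, system \eqref{micro} has a solution on $[0,T]$ with disjoint closed balls, such that $\sup_{n,t} \|u_n(t)\| < \infty$ and, for every $t \in [0,T]$,
\begin{equation} \label{conv}
u_n(t) \rightharpoonup u(t) \ \text{ in } H, \qquad \frac1n \sum_i \delta_{x_i(t)} \rightharpoonup \rho_t, \qquad \max_i \dist(x_i(t), \mO_t) \to 0 .
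\end{equation}

\msp
The idea is to build a machine out of the spheres. Two spheres separated by a very thin film act as a hinge: they can only spin, one relative to the other, about their line of centers. Three such spheres in a triangle act as a rigid body. If the normal constraints are independent, the films remain thin up to time $T$. With these parts, we assemble a linkage that has a single internal degree of freedom $s$. It is too thin to be felt by the fluid, except in many small balls, the {\em anchors}, which contain almost all the spheres. The linkage forces the anchors to follow $\Phi_s$, up to a common rigid displacement, and the anchors drag the fluid along. Only seven unknowns remain, which are determined by the balance of force, torque and power. The excess power $\int \Sigma : D(u)$ is dissipated in a small eddy, so that the machine runs at speed $\dot s = 1$.

\msp
Several ingredients have a history. That linkages can trace arbitrary curves goes back to Kempe \cite{Kem}; see \cite{KM}, \cite{Abel} for linkages without crossings, and \cite{LSS} for chains of hinges whose angles are simple functions of one parameter. Milton \cite{Mil} used periodic linkages with one degree of freedom to prescribe affine deformations of a metamaterial. The kinematic constraint at a contact is in the spirit of Starovoitov \cite{Sta}. The lubrication test function comes from the proofs of absence of collision \cite{HT,HiSa}, and the use of thin films as a glue from Maury's model \cite{Mau}. The anchors rely on the usual capacity effect \cite{CM}; see \cite{HH} for fixed thin trusses in a Stokes flow. We need specific versions of these ingredients, and prove them below. Our result is

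\begin{theorem} \label{main}
Assume \eqref{H1}-\eqref{H2}. Then $u$ is attainable if and only if, for each $t \in [0,T]$, there is a symmetric tensor field $\Sigma \in L^2(\R^3)^{3\times 3}$, vanishing outside $\mO_t$, such that
\begin{equation} \label{cond}
-\dv \big( 2D(u) + \Sigma \big) + \na p = g + \rho_t F \quad \text{in } \R^3, \qquad \int_{\mO_t} \Sigma : D(u) \ge 0 .
\end{equation}
In this case, the solutions can be chosen so that $u_n \to u$ in $C([0,T]; L^2_{loc})$ and, uniformly in $t$,
$$ \|u_n(t) - u(t)\|^2 \to \int_{\mO_t} \Sigma : D(u). $$
\end{theorem}

\section{Proofs}
\subsection{Proof of Theorem \ref{main}} \label{sec_main}
Set $f_t(w) = \int (g(t) + \rho_t F) \cdot w$. The existence of a tensor $\Sigma$ satisfying the equation in \eqref{cond} is equivalent to
\begin{equation} \label{balance}
(u(t), w) = f_t(w) \quad \text{for all $w \in H$ that are rigid in $\mO_t$}.
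\end{equation}
Indeed, by Korn's inequality and the divergence-free extension theorem, the map $w \mapsto D(w)|_{\mO_t}$ has closed range in $L^2$. Any continuous linear form vanishing on its kernel is therefore represented by some $\Sigma$. The dissipation is then
$$ \int \Sigma : D(u) = \gamma(t), \qquad \gamma(t) := f_t(u(t)) - \|u(t)\|^2 . $$
By the standard density theorem \cite[Chapter III]{Gal}, it is enough to check \eqref{balance} for fields that are rigid in a neighborhood of $\overline{\mO_t}$.

\msp
{\bf A reduced system.} Let $I$ be a compact interval, containing $[0,T]$ in its interior, such that $U(s)$ is not rigid in $\mO_s$ for any $s \in I$. Let $\mK$ be the product of a compact neighborhood of $\Id$ in the group $SE(3)$ of rigid displacements with $I$. For $q = (G,s) \in \mK$, we denote by $\mO_q$, $\rho_q$, $U_q$ the images of $\mO_s$, $\rho_s$, $U(s)$ under $G$. We identify a velocity $\dot q$ with the pair $\zeta = (R,\sigma) \in \mR \times \R$ such that $\dot G = R \circ G$ and $\dot s = \sigma$. Let
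$$ V(q) = \{ w \in H, \ \ w = R + \sigma U_q \text{ in } \mO_q \text{ for some } (R,\sigma) \in \mR \times \R \}. $$
The pair $\zeta(w) = (R(w),\sigma(w))$ is determined by $w$, since
\begin{equation} \label{nondeg}
|\zeta| \le C \|R + \sigma U_q\|_{L^2(\mO_q)}, \qquad q \in \mK .
\end{equation}
Given a Lipschitz function $\gamma \ge 0$ on $I$, we define $\bar u(t,q) \in V(q)$ by
\begin{equation} \label{reduced}
(\bar u, w) + \gamma(s) \, \sigma(\bar u) \, \sigma(w) = \int (g(t) + \rho_q F) \cdot w, \qquad \forall w \in V(q),
\end{equation}
and we consider the differential equation
\begin{equation} \label{ode}
\dot q = \zeta(\bar u(t,q)), \qquad q(0) = (\Id, 0).
\end{equation}
Its right-hand side is Lipschitz. To see this, write $w \in V(q)$ as the sum of $\sigma U_q$, of a fixed linear, smooth, compactly supported, divergence-free truncation of $R$, and of the push-forward by $G \circ \Phi_s$ of an element of $H_0 = \{ w \in H, \ w|_{\mO} = 0\}$. The map $G$ is an isometry, and $\Phi_s$ is smooth, preserves volume, and is the identity outside a compact set. After a change of variables, \eqref{reduced} becomes a coercive problem on the fixed space $H_0 \times \mR \times \R$. Its bilinear form and right-hand side depend smoothly, in norm, on $t$, $q$ and the number $\gamma(s)$.

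The same change of variables shows that under \eqref{balance}, the function $f_t(u(t)) - \|u(t)\|^2$ is smooth on $[0,T]$. Indeed, $u(t) - U(t)$ then corresponds to the solution of a coercive problem on $H_0$.

\msp
{\bf Necessity.} Let $u$ be attainable. A field that is rigid near $\overline{\mO_t}$ is admissible in \eqref{weak} for large $n$, and \eqref{balance} follows from \eqref{conv}. Taking $w = u_n$ gives
$$ \int_{t_1}^{t_2} \|u_n\|^2 dt = \int_{t_1}^{t_2} \!\! \int g \cdot u_n + \frac1n \sum_i F \cdot (x_i(t_2) - x_i(t_1)). $$
The right-hand side converges to $\int_{t_1}^{t_2} f_t(u) dt$. By lower semicontinuity, $\int_{t_1}^{t_2} \gamma \ge 0$ for all $t_1 < t_2$. As $\gamma$ is continuous, it is nonnegative.

\msp
{\bf Machines.} For the converse, we need some vocabulary. A {\em packing} is a configuration of balls with disjoint interiors, and a {\em contact} is a pair $(i,j)$ of tangent balls. A {\em flex} is a family $(R_i) \in \mR^n$ such that, at each contact, $R_j - R_i$ is an infinitesimal rotation about the line of centers. A smooth family of packings $X(s) = (x_i(s))_i$, $s \in I$, with the same contacts for all $s$, is a {\em machine} if, for all $s$:
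\begin{description}
\item[(M1)] the linear map sending $(v_i) \in (\R^3)^n$ to the family $\big( (v_j - v_i) \cdot (x_j - x_i) \big)$, indexed by the contacts, is onto;
\item[(M2)] the space of flexes has dimension $7$. It is spanned by $\mR$ and by a flex $\xi(s)$, smooth in $s$, which gives to the centers the velocities $X'(s)$.
\end{description}
For $q = (G,s)$, let $X_q$ and $\xi_q$ be the images of $X(s)$ and $\xi(s)$ under $G$, and set $E(q) \zeta = R + \sigma \xi_q$. We postpone the proofs of the next two statements, in which $W_1$ is the Wasserstein distance.

\begin{proposition} \label{prop_machine}
Assume \eqref{H1}. Let $U$ be any smooth, compactly supported, divergence-free field, and let $\eta > 0$. For all large $n$, there is a machine $X(s)$ made of $n$ balls of radius $r_n$ contained in $\mO_s$, such that for all $s \in I$:
\begin{description}
\item[i)] $W_1(\rho_{X(s)}, \rho_s) \le \eta$.
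\item[ii)] If $w \in H$ coincides in the balls with the flex $R + \sigma \xi(s)$, and $\zeta = (R,\sigma)$, then
$$ \|w - R - \sigma U(s)\|_{L^2(\mO_s)} + \Big| \int w \, d\rho_{X(s)} - \int \rho_s w \Big| \le \eta \big( \|w\| + |\zeta| \big). $$
\item[iii)] If $Y$ is a configuration of disjoint closed balls with $|Y - X(s)| \le r_n^2$, there is $w \in V_Y$ with
$$ \|w - U(s)\| + \Big| \int w \, d\rho_Y - \int \rho_s U(s) \Big| \le \eta . $$
\end{description}
\end{proposition}

\begin{proposition} \label{prop_shadow}
Fix a machine. Let $(Y^h, u^h)$ solve \eqref{micro} with initial centers $(1+h) X(0)$. For small $h > 0$, there are $T_h \in (0,T]$ and a $C^1$ curve $q^h : [0,T_h] \to \mK$ starting from $(\Id,0)$, such that $T_h = T$ or $q^h(T_h) \in \pa \mK$, and such that the balls do not touch on $[0,T_h]$. Moreover, uniformly on $[0,T_h]$,
$$ |Y^h - X_{q^h}| + \big| (u^h|_{B_i})_i - E(q^h) \dot q^h \big| \to 0, \qquad h \to 0 . $$
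\end{proposition}

\msp
{\bf Sufficiency.} Assume \eqref{cond}, and extend its dissipation $\gamma$ to $I$ by constants on both sides of $[0,T]$. For $q = (\Id,t)$, the field $u(t)$ satisfies \eqref{reduced} when $w$ is rigid in $\mO_t$, by \eqref{balance}, and when $w = u(t)$, by definition of $\gamma$. These fields span $V(q)$. Hence $\bar u(t,(\Id,t)) = u(t)$, and the solution of \eqref{ode} is $q(t) = (\Id,t)$.

We now add the eddy. Take $x_* \in \mO$, a divergence-free $z \in C^\infty_c(B(0,1))^3$ with $\|z\| = 1$, and $\alpha_k \in C^\infty_c(\R)$ with $\alpha_k^2 \to \gamma$ uniformly on $I$. Set
$$ z^k(s,x) = \alpha_k(s) \, k^{1/2} z \big( k (x - \Phi_s(x_*)) \big), \qquad U^k = U + z^k . $$
For $s \in I$ and $k$ large, $z^k(s)$ is supported in $\mO_s$, so that $U^k$ generates the same sets $\mO_s$ as $U$. Moreover,
$$ \|z^k\|^2 = \alpha_k^2, \qquad \|z^k\|_{L^2} \le C/k, \qquad \|\Delta z^k\|_{L^2} \le Ck . $$
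A trajectory of $U$ or $U^k$ that meets $B(\Phi_s(x_*),1/k)$ at some time stays within $C/k$ of $\Phi_s(x_*)$ at all times, by Gronwall's lemma. The other trajectories are common to both fields. Thus the density $\rho^k_s$ transported by $U^k$ is bounded by $\|\rho_0\|_{L^\infty}$ and satisfies $W_1(\rho^k_s,\rho_s) \le C/k$.

Apply Proposition \ref{prop_machine} to $U^k$ with $\eta = k^{-2}$, where $k = k(n) \to \infty$ so slowly that the machine exists for each large $n$. Then apply Proposition \ref{prop_shadow}. For fixed $n$, the fields $u^h(t)$ are bounded in $H$. Each of their weak accumulation points as $h \to 0$, with $t$ allowed to vary, is a flex of the limiting packing. The left-hand side of ii) passes to such limits, and the norm is lower semicontinuous. So we can fix $h = h_n$ small enough that the corresponding objects $Y_n, u_n, q_n, T_n$ and $\zeta_n = \dot q_n = (R_n,\sigma_n)$ satisfy the following on $[0,T_n]$: the balls lie in $\mO_{q_n}$, $|Y_n - X_{q_n}| \le r_n^2$, and
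\begin{equation} \label{pinned}
\|u_n - R_n - \sigma_n U^k_{q_n}\|_{L^2(\mO_{q_n})} + \Big| \int u_n \, d\rho_{Y_n} - \int \rho^k_{q_n} u_n \Big| \le \frac{C}{k^2} \big( 1 + \|u_n\| + |\zeta_n| \big).
\end{equation}
Here $C$ does not depend on $n$. From \eqref{nondeg} and \eqref{pinned}, $|\zeta_n| \le C(1 + \|u_n\|)$. Testing \eqref{weak} with $u_n$ then gives $\|u_n\|^2 \le C(1+\|u_n\|)$. Hence $u_n$ and $\zeta_n$ are uniformly bounded.

Take any times $t_n \in [0,T_n]$, evaluate all quantities at $t_n$, and extract a subsequence such that $t_n \to t$, $q_n \to q = (G,s)$, $\zeta_n \to (R,\sigma)$ and $u_n \rightharpoonup v$. By \eqref{pinned}, $v \in V(q)$ and $\zeta(v) = (R,\sigma)$. Fields that are rigid near $\overline{\mO_q}$ are admissible in \eqref{weak} for large $n$. So, by i), $v$ satisfies \eqref{reduced} for every $w$ that is rigid in $\mO_q$. Next, we test \eqref{weak} with the field given by iii):
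$$ (u_n, U_{q_n}) + (u_n, z^k_{q_n}) = \int (g(t) + \rho_q F) \cdot U_q + o(1). $$
By \eqref{pinned} and the bounds on $z^k$,
$$ (u_n, z^k_{q_n}) = - \int \big( R_n + \sigma_n U^k_{q_n} \big) \cdot \Delta z^k_{q_n} + O(1/k) \ \to \ \sigma \gamma(s). $$
Thus $v$ satisfies \eqref{reduced} for $w = U_q$ as well, and $v = \bar u(t,q)$.

Since the times $t_n$ were arbitrary, $\dot q_n - \zeta(\bar u(t,q_n)) \to 0$ uniformly on $[0,T_n]$. By Gronwall's lemma, $q_n(t)$ converges uniformly to $(\Id,t)$, which stays in the interior of $\mK$. Therefore $T_n = T$ for large $n$, and $u_n(t_n) \rightharpoonup u(t)$ whenever $t_n \to t$. This proves \eqref{conv} and the convergence in $C([0,T];L^2_{loc})$. Finally, \eqref{weak} and \eqref{pinned} give $\|u_n(t_n)\|^2 \to f_t(u(t)) = \|u(t)\|^2 + \gamma(t)$, which yields the last assertion. \qed

\subsection{Proof of Proposition \ref{prop_shadow}} \label{sec_lub}
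In this paragraph, constants may depend on the machine, and we rescale so that the radius is $1$. For two balls at a small distance $d \ge 0$, we use coordinates $x = (x',x_3)$ with origin at the midpoint $m$ of the centers, and $e_3$ along the line of centers. For $|x'| < 1/2$, the film between the balls is
$$ |x_3| < b(x'), \qquad b(x') = \frac d2 + 1 - \sqrt{1 - |x'|^2} . $$
Let $\Theta(y) = \frac12 + \frac34 y - \frac14 y^3$ on $[-1,1]$, extended by $0$ on the left and by $1$ on the right, and set $\chi = \Theta(x_3/b)$. For $d > 0$ this function is $C^{1,1}$, and in the film
\begin{equation} \label{chi}
|x|^2 \le C b, \qquad |\pa_3^j \na_{x'}^k \chi| \le C b^{-j-k/2}, \quad j + k \le 2 .
\end{equation}

\begin{lemma} \label{lem_hinge}
Let $w \in H$ be rigid in both balls, with relative motion $v + \omega \times (x-m)$. Then $|v| + |\omega \times e_3| \le \epsilon(d) \|w\|$, where $\epsilon(d) \to 0$ as $d \to 0$.
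\end{lemma}

\begin{proof}
By weak compactness, it is enough to show that $v = \omega \times e_3 = 0$ when $d = 0$. Subtracting a rigid field, we may assume that $w$ vanishes in the lower ball and equals $R = v + \omega \times x$ in the upper one. Integration in $x_3$ gives $\int |R(x',b)|^2 \, b^{-1} dx' < \infty$. Since $b \sim |x'|^2/2$, this forces $v = 0$.

The flux $J(x') = \int_{-b}^b w' dx_3$ satisfies
$$ - \dv_{x'} J = R \cdot (-\na b, 1) = (\omega \times x') \cdot e_3 + O(|x'|^2). $$
Suppose that $\omega \times e_3 \neq 0$. For small $\varrho$, the right-hand side exceeds $c \varrho$ on some disk of radius $\varrho/2$ centered at distance $\varrho$ from the origin. Let $S$ be the part of the film above this disk. It has thickness $O(\varrho^2)$ and volume $O(\varrho^4)$. Testing with a bump function on the disk, we get
$$ c \varrho^3 \le \frac{C}{\varrho} \int_S |w| \le C \varrho \int_S |\na w| \le C \varrho^3 \|\na w\|_{L^2(S)} . $$
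This is impossible as $\varrho \to 0$.
\end{proof}

\begin{lemma} \label{lem_gap}
Let $Y$ be a configuration of disjoint closed balls in a sufficiently small fixed neighborhood of $\{X_q, \ q \in \mK\}$. For each contact $c$ of the machine, let $d_c$ be the distance between the corresponding balls of $Y$, and let $\Lambda = \max_c |\log d_c|$. Under the dynamics \eqref{micro},
$$ |\dot d_c| \le C \, d_c \, \Lambda^{1/2} . $$
\end{lemma}

\begin{proof}
Fix a contact $c_0$. Condition (M1) is open. So there are bounded vectors $v_i$ such that the component of $v_j - v_i$ along the axis $e_3$ of the contact $(i,j)$ equals $1$ at $c_0$, and $0$ at all other contacts. In the coordinates of a contact $c$, the field
$$ \psi^c[v] = x_3 \, v' \times e_3 + \tfrac12 v_3 \, e_3 \times x $$
has constant curl $v$. Two such potentials differ by a gradient, which can be cut off. We can thus find smooth fields $\psi_i$ with $\curl \psi_i = v_i$, and $\psi_i = \psi^c[v_i]$ in a fixed neighborhood of each contact $c$ of the ball $i$. Choose compactly supported functions $\chi_i$, equal to $1$ in $B_i$ and to $0$ in the other balls, such that $\chi_j = 1 - \chi_i = \chi$ near the contact $(i,j)$, and with bounded first and second derivatives elsewhere. Then
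$$ W = \sum_i \curl (\chi_i \psi_i) $$
belongs to $V_Y$ and equals $v_i$ in $B_i$. Outside the films $\{|x'| < \varrho_0, \ |x_3| < b\}$, with $\varrho_0$ small and fixed, $W$ and $\na W$ are bounded. In the film of $c = (i,j)$, we have $W = v_i + \curl (\chi \psi^c[v_j - v_i])$. Note that
$$ \curl \big( \tfrac12 \chi \, e_3 \times x \big) = -\tfrac12 \pa_3 \chi \; x' + \big( \chi + \tfrac12 x' \cdot \na_{x'} \chi \big) e_3 . $$
By \eqref{chi}, $W$ is bounded in $L^1$, and $\na W = O(1/b)$ in the films, except for one term: at $c_0$,
$$ \pa_3 W' = \frac{3 x_3}{4 b^3} \, x' + O(1/b). $$
The $L^2$ norm of $1/b$ in a film is $O(\Lambda^{1/2})$. The solution $u$ of \eqref{weak} is bounded in $H$, so that testing with $W$ gives
\begin{equation} \label{mainterm}
\Big| \int_{|x'| < \varrho_0} \int_{-b}^b \frac{3 x_3}{4 b^3} \, x' \cdot \pa_3 u' \, dx_3 \, dx' \Big| \le C \Lambda^{1/2}.
\end{equation}
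We integrate by parts in $x_3$. The boundary terms vanish, because the radial component of a rigid field has zero mean on every circle centered on the axis. By incompressibility, the outward flux of $u$ through $\{|x'| = \varrho, \ |x_3| < b\}$ is $-\pi \varrho^2 \dot d_{c_0}$. Hence the integral in \eqref{mainterm} equals
$$ \frac{3\pi}{4} \, \dot d_{c_0} \int_0^{\varrho_0} \frac{\varrho^3}{b^3} \, d\varrho . $$
The range $\varrho^2 < d_{c_0}$ shows that the last integral is at least $1/(C d_{c_0})$.
\end{proof}

\noindent
We turn to the proposition. Let $\mathbf R(t) = (u^h|_{B_i})_i$, which is bounded. Let $\Pi(q)$ be the left inverse of $E(q)$ that vanishes on the orthogonal of its range. It is smooth in $q$, and we define $q = q^h$ by $\dot q = \Pi(q) \mathbf R(t)$. We work on the maximal interval on which the balls are disjoint, $q \in \mK$, $t \le T$, and $|Y^h - X_q|$ stays below a small constant for which Lemma \ref{lem_gap} applies.

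Initially all the $d_c$ equal $2h$. Lemma \ref{lem_gap} shows first that $\Lambda^{1/2}$ is uniformly Lipschitz in time, and then that
$$ |\log d_c(t) - \log (2h)| \le C |\log h|^{1/2}. $$
So the balls cannot collide, and $\max_c d_c(t) \to 0$ uniformly as $h \to 0$.

Let $A(Y) \mathbf R$ collect the quantities $(v, \omega \times e_3)$ of Lemma \ref{lem_hinge} over all contacts. The linear map $A(Y)$ is smooth in $Y$. By (M2), the kernel of $A(X_q)$ is the range of $E(q)$, so that $A(X_q)$ has constant rank on $\mK$. By Lemma \ref{lem_hinge},
$$ |\mathbf R - E(q) \dot q| \le C |A(X_q) \mathbf R| \le C |Y^h - X_q| + o(1). $$
The same bound follows for $|\frac{d}{dt}(Y^h - X_q)|$. By Gronwall's lemma, $|Y^h - X_q| \to 0$ uniformly. For small $h$, the interval can therefore end only at time $T$ or on $\pa \mK$. \qed

\subsection{Construction of a linkage} \label{sec_link}
This paragraph is purely geometric. A {\em linkage} consists of finitely many {\em links} $L$, each a smooth embedded compact arc $\Gamma_L$, and of finitely many {\em hinges}. A hinge joins two links $L, L'$. It is given by interior points $p \in \Gamma_L$, $p' \in \Gamma_{L'}$, used by no other hinge, and by unit vectors $e, e'$ normal to the arcs at these points. An {\em assembly} is a family of displacements $G_L \in SE(3)$ such that, at each hinge,
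\begin{equation} \label{hinge}
G_L(p) = G_{L'}(p'), \qquad (\na G_L) e = (\na G_{L'}) e' .
\end{equation}
These are five scalar equations. Their linearization says that the relative velocity of the two links is a rotation about the axis of the hinge. An assembly is {\em regular} if the linearized equations are independent and have a solution space of dimension $7$. It is {\em embedded} if the arcs $G_L \Gamma_L$ are disjoint, except that two of them meet at each hinge, with distinct tangent lines. A {\em mechanism} is a smooth curve $(G_L(s))_L$, $s \in I$, of regular embedded assemblies, whose velocity is never a common rigid motion.

\begin{proposition} \label{prop_link}
Let $\Psi_s$, $s \in I$, be a smooth family of diffeomorphisms of $\R^3$ with $\Psi_0 = \Id$. Assume that $\Psi_s$ acts as a translation on each of finitely many disjoint balls $\overline B(y_a,3\delta) \subset \mO$. Then there is a mechanism, contained in $\Psi_s(\mO)$ for each $s$, with distinct links labeled by the indices $a$, such that:
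\begin{itemize}
\item $G_a(s)$ is as close as we wish, in $C^1(I)$, to the translation by $\Psi_s(y_a) - y_a$;
\item $\Gamma_a$ enters and leaves the anchor $A_a = \overline B(y_a,\delta)$ once, transversally, and $G_a(s) A_a$ meets no other link.
\end{itemize}
\end{proposition}

\begin{proof}
{\em Step 1: a moving polygon with right angles.} Choose a smooth embedded arc $P : [0,1] \to \mO \setminus \cup_a A_a$ that meets each $B(y_a,2\delta)$, and a smooth unit normal field $N$ along it. Let $P_s = \Psi_s \circ P$ and $N_s = (\na \Psi_s \circ P) N$, and fix $M > \sup |P_s'|$. Divide $[0,1]$ into intervals of small length $\ell$. Join $P_s(j\ell)$ to $P_s((j+1)\ell)$ by two segments of length $M \ell$, in the half-plane bounded by the line through these points and directed by $N_s(j\ell)$.

After magnification by $1/\ell$ around any vertex, this polygon approaches a planar sawtooth, uniformly in $s$, with angles bounded away from $0$ and $\pi$. As $P_s$ is embedded, for small $\ell$ the polygon is simple and lies in $\Psi_s(\mO \setminus \cup_a A_a)$. Its edge vectors $d_i(s)$ have constant length, and consecutive ones are not parallel. In $\Psi_s(B(y_a,2\delta))$, it moves by translation.

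For each $a$, pick at $s = 0$ a vertex in $B(y_a,2\delta)$, between edges $d_i$ and $d_{i+1}$. Join it to $A_a$ by a smooth arc in $B(y_a,2\delta)$, the {\em stalk}, which does not meet the polygon again. We take the stalk to start with a straight segment in the direction $d_i \times (d_i \times d_{i+1})$. This direction differs from those of $-d_i$ and $d_{i+1}$.

Now insert, between any two consecutive edges $d_i$, $d_{i+1}$, an edge of length $\ell'$ in the direction $d_i \times d_{i+1}$, translating the rest of the polygon accordingly. Each stalk, with its anchor, remains attached to the end of its edge $d_i$. The edges $d_i$ and $d_{i+1}$ now lie in distinct parallel planes, and the vertices have moved by $O(\ell'/\ell)$ in $C^1(I)$. For small $\ell'$, we obtain a simple moving polygon with constant edge lengths and right angles, which the stalks meet only at their roots. A corner with incoming and outgoing directions $e^-, e^+$ carries the frame $(e^-, e^+, e^- \times e^+)$, and stalks start in the direction $e^- \times e^+$. We discard the first and last edges. The motion of all corner frames is determined by that of the first one, by the edge lengths, and by the dihedral angle along each edge, which is a smooth real function of $s$.

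\msp
{\em Step 2: coupling two hinges.} All the claims of this step are local near a rest position. First, one can impose that a point $Z$ attached to one link and a point $Z' \neq Z$ attached to another remain at constant distance. To do so, join the two links through four intermediate links and five hinges. The first three axes pass through $Z$ and have independent directions. The last two pass through $Z'$, and their directions form a basis with $Z' - Z$. The five infinitesimal rotations are independent, and each preserves the distance. Thus the five angles are local coordinates on the hypersurface of relative positions with the given distance. We call this device a {\em bar}.

Next, consider two links hinged on a common base link, with axes through a point $O$ and unit directions $e, e'$ such that $e \cdot e' \notin \{0,\pm1\}$. Let $\alpha, \alpha'$ be their angles of rotation, and let $f$ be a unit vector normal to $e$ and $e'$. Put a bar between the point $O + f/4$ of the first link and the point $O + e' \times f/4$ of the second. It keeps the rotated vectors orthogonal:
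$$ (\cos \alpha \, f + \sin \alpha \, e \times f) \cdot (\cos \alpha' \, e' \times f - \sin \alpha' \, f) = 0, \quad \text{that is} \quad \tan \alpha' = (e \cdot e') \tan \alpha . $$
This is the relation of a Cardan joint. Exchanging the roles of the two links gives the ratio $(e \cdot e')^{-1}$. We can compose such relations, using intermediate links hinged on the base. A detour $e \to e' \to e$ multiplies the ratio by any prescribed positive number. A detour around three coplanar directions at mutual angles $2\pi/3$ changes its sign. Hence, for any two axes through $O$ and any $\lambda \neq 0$, we can impose $\tan \alpha' = \lambda \tan \alpha$.

\msp
{\em Step 3: modules.} We form a chain of base links $L_1, L_2, \dots$, in which $L_{j+1}$ is hinged on $L_j$ with angle $\theta_j$. To $L_j$ is attached a unit cube. The axes of the hinges $j-1$ and $j$ pass through its center and are normal to an input face and an output face. These faces are opposite (a {\em straight module}) or adjacent (a {\em corner module}). At rest, the output face of a cube is the input face of the next. By Step 2, with $L_j$ as the base, we impose
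\begin{equation} \label{ratio}
\tan \theta_j = \lambda_j \tan \theta_{j-1},
\end{equation}
with $\lambda_j \in \{\pm 1, \pm 2, \pm \frac12\}$ for straight modules and $\lambda_j = 1$ for corner modules. In the first module the coupling is omitted, so that $\theta_1$ is free.

We now draw the arcs, at rest, once for each type of module. A hinge point can be placed anywhere on its axis. We place the hinge $j$, and all the hinges of the coupling, at distinct points inside the cube $j$. Through each of them, we draw two short non-parallel segments normal to the axis, one for each link. On the face between the cubes $j$ and $j+1$, we fix two standard points, at which $L_j$ and $L_{j+1}$ cross it normally. We then connect the pieces of each link by disjoint smooth arcs inside the cubes, which is possible in dimension three. In this way $L_j$ starts in the cube $j-1$, crosses the cube $j$, and ends in the cube $j+1$. We add one variant of the corner module, in which $L_j$ leaves and re-enters the cube along two parallel strands, within $1/4$ of the center of the face with normal $e^- \times e^+$.

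There are finitely many types of modules. So there is $\tau_0 \in (0,1)$, independent of the length of the chain, with the following property. If all $|\tan \theta_j| \le \tau_0$, the local statements of Step 2 hold, any three consecutive modules are embedded, and the arcs drawn in a cube stay within $1/10$ of that cube.

In this range, the velocities of all links are determined by the velocity of $L_1$ and by $\dot \theta_1$, which are arbitrary. The linearized equations have therefore a solution space of dimension $7$. Let us count unknowns minus equations. The link $L_1$ contributes $6$. Each further base link, and each intermediate link hinged on a base, contributes $6 - 5 = 1$. Each bar contributes $24 - 25 = -1$. A coupling has one more bar than intermediate links, and there is one coupling fewer than there are angles $\theta_j$. The total is $7$, so the equations are independent and the assemblies are regular.

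\msp
{\em Step 4: prescribing the dihedral angles.} Let $s \mapsto \tau(s)$ be an affine bijection from $I$ onto $J = [\tau_0/2,\tau_0]$, and set $\tan \theta_1 = \tau$. We put a corner module at each corner of the polygon, and a row of straight modules along each edge. The first and the last hinge of each row will have tangent $\tau$. Since the hinges of a row are coaxial, the dihedral angle along the edge is, up to a fixed constant, the sum of their angles. After a hinge of tangent $\tau$, relation \eqref{ratio} allows the sequence of tangents
$$ -\tau, \tau, \ -\frac\tau2, \frac\tau2, \ \dots, \ -\frac{\tau}{2^k}, \frac{\tau}{2^k}, \quad \pm \frac{\tau}{2^k}, \quad -\frac{\tau}{2^k}, \frac{\tau}{2^k}, \ \dots, \ -\tau, \tau . $$
It adds $\pm \arctan(2^{-k} \tau)$ to the dihedral angle. By concatenation, we can add any element of the additive group generated by these functions.

This group is dense in $C^1(J)$. Indeed, suppose that its closure contains all real multiples of $\tau, \tau^3, \dots, \tau^{2j-1}$, a condition which is empty for $j = 0$. Then it contains the Taylor remainder of $\arctan(2^{-k}\tau)$, which is
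$$ 2^{-(2j+1)k} \Big( \frac{(-1)^j}{2j+1} \tau^{2j+1} + o(1) \Big) \quad \text{in } C^1(J), \quad k \to \infty . $$
Suitable integer multiples converge to any real multiple of $\tau^{2j+1}$. So the closure contains all odd polynomials, and these are dense because $J \subset (0,\infty)$.

We thus choose rows whose dihedral angles approximate those of Step 1 in $C^1(I)$. We then scale all the modules to a small size $\ell''$, and lengthen each row by pairs $(-\tau,\tau)$ until it has the length of its edge, up to $O(\ell'')$. This does not change the dihedral angles. The first corner link is given exactly the motion of Step 1. All corner links then follow their frames as closely as we wish in $C^1(I)$. At the root of a stalk, we use the variant module. Its two strands run along the stalk and are joined inside the anchor. This is the link $a$.

It remains to check that the assemblies are embedded. For a good approximation and small $\ell''$, modules on disjoint edges are disjoint, because the polygon is simple. The same holds for the anchors, and for the stalks away from their roots. Two modules on the same edge, or on adjacent edges, whose indices differ by at least three, are separated by the coordinate along one of these edges. Finally, near a root and in units of $\ell''$, the strands lie in $\{|x \cdot e^\pm| \le 1/4\}$, while the adjacent rows lie in $\{x \cdot e^- \le -2/5\}$ and $\{x \cdot e^+ \ge 2/5\}$. As $\dot \theta_1 \neq 0$, we have a mechanism.
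\end{proof}

\subsection{Proof of Proposition \ref{prop_machine}}
We write $r = r_n$. We first fix a small $\eps > 0$, then a mechanism, and finally let $n \to \infty$. The constants in the terms $O(\eps)$ and $O(\eps^{1/2})$ below depend only on $U$, $\mO$, $\rho_0$ and $I$.

\msp
{\bf The anchors.} Let $y_a$ be the points of $\eps \Z^3 \cap \mO$ at distance more than $\eps$ from $\pa \mO$, and let $y_a(s) = \Phi_s(y_a)$. For a suitable $C$, the balls $D_a = B(y_a(s), C\eps)$ cover $\mO_s$ with bounded overlap. Choose weights $m_a > 0$ of sum one with $W_1(\sum m_a \delta_{y_a}, \rho_0) = O(\eps)$, and set $\delta = \eps^2$.

Near $y_a(s)$, the field $U - U(s,y_a(s))$ has a vector potential that vanishes to second order and is smooth in $(s,x)$. Cutting these potentials off at scale $\delta$, we get a smooth divergence-free field $\tilde U$ which equals $U(s,y_a(s))$ in $B(y_a(s),3\delta)$, equals $U$ outside the balls $B(y_a(s),4\delta)$, and satisfies $\|\tilde U - U\|^2 \le C \eps^{-3} \delta^3 = C\eps^3$. We apply Proposition \ref{prop_link} to its flow, which maps $\mO$ onto $\mO_s$.

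Let $R_L(s) \in \mR$ be the velocity field of the link $L$. We take the approximation so good that $G_a(s) A_a \subset B(y_a(s),2\delta)$, that $|R_a(s) - U(s,y_a(s))| \le \eps$ in this ball, and that one more cut-off of potentials yields a smooth compactly supported $w^0_s \in H$ with
\begin{equation} \label{w0}
w^0_s = R_a(s) \ \text{ in } B(y_a(s),2\delta) \ \text{ for all } a, \qquad \|w^0_s - U(s)\| = O(\eps).
\end{equation}

\msp
{\bf The balls.} Let $Q_a \subset A_a$ be a cube of side $\delta$ centered at $y_a$, and choose $d_a$ such that
$$ d_a^2 \sim \frac{\delta^3}{m_a n r}. $$
By \eqref{H1}, $d_a / r \to \infty$ and $d_a^2 \log(d_a/r) \to 0$. Inside $A_a$, we replace $\Gamma_a$ by a curve that crosses $Q_a$ back and forth along all the parallel lines of a square array of mesh $d_a$. It makes its U-turns outside $Q_a$, and is connected to the rest of the link by two arcs of bounded length. We can ensure that it has a tubular neighborhood of radius comparable to $d_a$.

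Along each link, we place the centers of successive tangent balls of radius $r$, the {\em chain balls}. We choose along the link a unit normal field $N$, slowly varying at scale $r$, with $N = -e$ on $L$ and $N = e'$ on $L'$ at each hinge point. To the $i$-th pair of consecutive chain balls, we add a {\em locking ball} tangent to both. Seen from their contact point, its center lies in a direction that makes the angle $(-1)^i \pi/4 + o(1)$ with $N$. At scale $r$ the link is asymptotically straight. For a straight link, centers of locking balls are at distance at least $\sqrt{10} \, r$ from each other and from the other chain centers. So there are no further contacts within a link.

The cube $Q_a$ contains $(1+o(1)) \delta^3/(r d_a^2) = (1+o(1)) m_a n$ balls, and there are $o(n)$ balls outside the cubes. We adjust $d_a$ by a factor $1+o(1)$ so that the total does not exceed $n$. We reach exactly $n$ by giving $o(n)$ pairs in the cubes a second locking ball, opposite to the first one.

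At each hinge, let $x, x'$ be chain centers nearest to $p, p'$. In \eqref{hinge}, we replace $p$ by $x + re$ and $p'$ by $x' - re'$. This is a perturbation of size $O(r)$ of a regular system. The implicit function theorem gives a smooth curve $(G^n_L(s))_L$ of regular solutions, which converges in $C^1(I)$ to $(G_L(s))_L$. Let $X(s)$ be the resulting configuration of balls.

The two selected balls of a hinge are now tangent, and their line of centers is the axis of the hinge. There is no other contact or overlap between different links. Indeed, since the mechanism is embedded, two such balls at distance less than $r$ must be within $O(r)$ of a hinge. At that scale, and uniformly in $s$, the configuration approaches two straight chains with distinct directions, lying in the planes $x_3 = \mp r$, whose locking balls are centered in $x_3 < -r$ and $x_3 > r$ respectively. In this limit, only the selected balls touch.

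\msp
{\bf The family $X(s)$ is a machine.} Remove the balls one at a time: first the locking balls, then the chain balls of each link, starting from one end. When it is removed, each ball has at most two remaining contacts, with independent directions. Putting the balls back in reverse order, we can choose each $v_i$ so as to prescribe the normal relative velocities at these contacts. This is (M1).

For three mutually tangent balls, the relative motions of a flex are rotations about the three sides of the triangle of centers, and their sum is zero. Evaluating this sum at each vertex shows that all three vanish. A flex is therefore a single rigid motion on each link, and the remaining conditions are the linearized hinge equations. Regularity gives (M2), with $\xi(s)$ the velocity of $(G^n_L(s))_L$.

\msp
{\bf Proof of i) and ii).} The count of the balls gives $W_1(\rho_{X(s)},\rho_s) \le O(\eps) + o(1)$. Let $w$ be as in ii), and let $\tilde R_a$ be its rigid motion on the link $a$. We denote by $Q_a'$ and $A_a'$ the images of $Q_a$ and $A_a$ under $G^n_a(s)$. The field $v = w - \tilde R_a$ vanishes in the chain balls along each line of the array. We apply Poincar\'e's inequality in cylinders of radius and length $2r$ along these lines, and then integrate radially from $r$ to $d_a$. This gives
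$$ \int_{Q'_a} |v|^2 \le C d_a^2 \log(d_a/r) \int_{A'_a} |\na v|^2 . $$
Thus the mean $\bar w_a$ of $w$ over $Q'_a$ satisfies
$$ \big| \bar w_a - (R + \sigma U(s))(y_a(s)) \big| \le \big( O(\eps) + o(1) \big) (\|w\| + |\zeta|). $$
On the other hand, the Sobolev--Poincar\'e inequality in $L^6(D_a)$ yields
$$ \int_{D_a} |w - \bar w_a|^2 \le C \frac{\eps^3}{\delta} \int_{D_a} |\na w|^2 = C \eps \int_{D_a} |\na w|^2 . $$
Summing over $a$, we find
$$ \|w - R - \sigma U(s)\|_{L^2(\mO_s)} \le \big( O(\eps^{1/2}) + o(1) \big) (\|w\| + |\zeta|). $$
The $o(n)$ balls outside the cubes have velocities bounded by $|\zeta|$ times a constant depending on the mechanism. Hence
\begin{equation} \label{meanvel}
\int w \, d\rho_{X(s)} = \int \rho_s \, (R + \sigma U(s)) + \big( O(\eps) + o(1) \big) |\zeta| .
\end{equation}
As $\rho_s$ is bounded, i) and ii) follow for $\eps$ small and $n$ large.

\msp
{\bf Proof of iii).} By compactness of $I$, it is enough to consider sequences $s_n \to s$ and $Y = Y_n$ with $|Y - X(s_n)| \le r^2$, and to find $w \in V_Y$ for which the left-hand side of iii) is $O(\eps) + o(1)$. Links, anchors and hinge points $p_c$ are now taken in their limit position, given by $G_L(s)$.

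For a hinge $c$ joining $L$ to $L'$, let $m_c$ be the midpoint and $e_c$ the direction of the two selected centers of $Y$. They converge to the point and the direction of the hinge. The kernel of a surjective linear map depends continuously on the map. So there are rigid fields $R^n_L \to R_L(s)$ such that, at each hinge,
$$ R^n_{L'} - R^n_L = \omega_c \times (x - m_c) = \curl \psi_c, \qquad \psi_c = -\tfrac12 |x - m_c|^2 \omega_c, \qquad \omega_c \in \R e_c . $$
We shall build $w$ equal to $R^n_L$ in the balls of each link $L$. Its mean velocity is then estimated as in \eqref{meanvel}, and it remains to make $\|w - w^0_s\|$ small.

Let $\kappa > 0$ be so small that the balls $B(p_c,2\kappa)$ are disjoint, avoid the anchors, and meet only the two arcs of their hinge. Let $\phi_c$ be a standard cut-off function supported in this ball and equal to $1$ in $B(p_c,\kappa)$. The description of the hinge given above shows the following. If $x$ and $y$ are points of $B(p_c,2\kappa)$ in balls of the two different links, and $|x - m_c| \ge r/8$, then $|x - y| \ge |x - m_c|/C$. Hence there is a function $\chi_c$ on $B(p_c,2\kappa)$ which equals $0$ in the balls of $L$ and $1$ in those of $L'$, which coincides in $B(m_c,r/4)$ with the rescaled function $\chi$ of Paragraph \ref{sec_lub}, and which satisfies $|\na^k \chi_c| \le C |x - m_c|^{-k}$, $k \le 2$, elsewhere. Set
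$$ z_c = \curl (\phi_c \chi_c \psi_c). $$
Outside the film, $\na z_c$ is bounded. Since $\psi_c$ is parallel to $e_c$, its curl involves no derivative along the axis. So \eqref{chi} gives $|\na z_c| \le C b^{-1/2}$ in the rescaled film, and this is square integrable uniformly in the gap. Therefore
\begin{equation} \label{zc}
\|z_c\|^2 \le C (\kappa^3 + r^3),
\end{equation}
where $C$ depends on the mechanism but not on $\kappa$ or $n$.

For each link $L'$, set $T^n_{L'} = R^n_{L'} - \sum_c \curl(\phi_c \psi_c)$, where the sum is over the hinges of which $L'$ is the second link. These fields converge smoothly to limits $T_{L'}$. The fields of two links agree in the ball $B(p_c,\kappa)$ of their hinge, and $T_a = w^0_s$ near the anchor $a$. We claim that there are fixed neighborhoods of the links, each including the anchor of the link if it has one, and fields $w^1_n \in H$, such that
\begin{equation} \label{claim}
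w^1_n = T^n_L \ \text{ in the neighborhood of } L, \qquad \limsup_n \|w^1_n - w^0_s\| \le \eps .
\end{equation}
Granting this, $w = w^1_n + \sum_c z_c$ equals $R^n_L$ in the balls of $L$ for large $n$. We conclude by \eqref{w0} and \eqref{zc}, taking $\kappa$ small.

To prove the claim, consider first the limit fields $T_L$. At each hinge point, and at each end of a link, take a potential of $T_L - w^0_s$ that vanishes at this point. Cut it off at a scale $\kappa' \ll \kappa$, and add its curl to $w^0_s$. The cost is $O(\kappa'^{1/2})$ in norm. The difference between $T_L$ and the modified field now vanishes near these points and near the anchor of $L$. Along the links, it is thus supported in the interior of finitely many disjoint compact subarcs, which avoid the anchors and the other links.

In a tube around such a subarc, we view the difference as a closed $2$-form, and apply Poincar\'e's homotopy formula to the retraction onto the subarc. A $2$-form restricts to zero on a curve. So we get a smooth potential $\psi$, which vanishes on the subarc and near both ends of the tube. We add $\curl(\phi(\varrho) \psi)$, where $\varrho$ is the distance to the subarc and $\phi = 1$ near $0$. Since $|\psi| \le C\varrho$, its squared norm is at most
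$$ C \int_0^\infty \big( \phi^2 + |\phi'|^2 + \varrho^2 |\phi''|^2 \big) \varrho \, d\varrho . $$
A logarithmic cut-off makes this as small as we wish, with arbitrarily small support. This proves \eqref{claim} for the limit fields.

For $T^n_L$, we first add near each anchor the curl of a cut-off potential of $R^n_a - R_a(s)$, which tends to zero. We then repeat the same operations with the same cut-off functions. These operations are linear and continuous for smooth convergence, so \eqref{claim} follows. \qed

\section{Further discussion of the hypotheses}
We first show that conditions \eqref{cond} leave a great deal of freedom. They hold for every solution of \eqref{macro} with
$$ \Sigma = 2 \mu \, 1_{\mO_t} D(u), \qquad \mu \ge 0 \ \text{ bounded}, $$
where $\mu$ may depend in any way on $t$, $x$, $\rho$ and $D(u)$. All such solutions that satisfy \eqref{H2} are attainable.

\msp
For an explicit example, let $g = 0$, $|F| = 1$, and let $\rho_0$ be uniform in the unit ball. The Hadamard--Rybczynski flow of a drop with viscosity ratio $m \ge 1$ keeps the drop spherical. Inside the drop it is polynomial and not rigid, and the drop falls at the speed
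$$ \frac{1}{2\pi} \, \frac{1+m}{2+3m} . $$
The transport-Stokes system corresponds to $m = 1$, and to the speed $\frac{1}{5\pi}$. We may let $m$ depend smoothly on time. Theorem \ref{main} then shows that a uniform spherical cloud can fall with {\em any} prescribed smooth speed with values in $(\frac{1}{6\pi}, \frac{1}{5\pi}]$.

\msp
More generally, fix $g$, $F$ and $\rho_0$ such that the Stokes flow $v \in H$ generated by $g(0) + \rho_0 F$ is not rigid in $\mO$. Let $\mathbb P$ be the orthogonal projection of $H$ onto the fields that are rigid in $\mO$. Take any $U$ with $(v - \mathbb P v, U(0)) \neq 0$, which excludes only a hyperplane, and solve \eqref{ode} with $\gamma = 0$. The solution $q = (G,s)$ is smooth. Moreover $\dot s(0) \neq 0$, for otherwise $\bar u = \mathbb P v$ at $t = 0$, and \eqref{reduced} would fail for $w = U(0)$. For a short time, $\bar u(t,q(t))$ therefore satisfies \eqref{H2} and \eqref{cond}, with zero extra dissipation, and it moves the cloud by $G(t) \circ \Phi_{s(t)}$. So, for given forces, every such path of deformations is attained for a short time, up to rigid displacements and a change of time, and with strong convergence in $H$.

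\msp
As regards \eqref{H1}, the lower bound on $r_n$ is used only to fill the anchors. It allows $n \sim r_n^{-\beta}$ for any $1 < \beta < 3$. It is conjectured in \cite{BFRZ}, for the Navier--Stokes system, that $n \sim r_n^{-2}$ is the optimal threshold for a cloud of balls to have no effect. The inertialess analogue of this statement fails, even for weightless balls. Indeed, take $F = 0$, $u = U$ satisfying \eqref{H2}, and $g = -\dv(2(1+\mu) D(U))$, with $\mu \ge 0$ smooth, supported inside the moving cloud, and such that $\mu D(U) \not\equiv 0$. Then $u$ is attainable, and it is not the Stokes flow generated by $g$. We make no claim about the system with inertia.

\msp
Finally, our initial data are far from those for which the transport-Stokes system has been derived. Their gaps are positive, but they are chosen last and are not quantified. By continuous dependence, for each $n$ an open set of initial positions has the same behavior, but we do not claim that such data are likely under a natural random law. Theorem \ref{main} shows how much the separation assumptions accomplish: diluteness and \eqref{H0} alone imply nothing about a smooth deforming limit beyond the balance of momentum and the energy inequality.

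\end{document}
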